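# Hjorth's conjecture on interval homeomorphisms and Ghys's problem on closed circle groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Hjorth's conjecture that every Borel action of the homeomorphism group of the interval is classifiable by countable structures. The same holds for the line, for the circle, and for all closed subgroups of these groups. We also show that each such closed subgroup either is non-archimedean or contains a nontrivial flow. With a theorem of Giblin and Markovic, this completes the classification of closed transitive subgroups of $\mathrm{Homeo}_+(S^1)$ proposed by Ghys.

## 1. Introduction

An equivalence relation $E$ on a standard Borel space is *classifiable by countable structures* if there is a Borel assignment $x\mapsto T(x)$ of countable structures such that $xEy\iff T(x)\cong T(y)$. Equivalently, $E$ is Borel reducible to isomorphism of countable graphs.

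Hjorth proved that conjugacy of homeomorphisms of $[0,1]$ is Borel bireducible with graph isomorphism, while conjugacy of homeomorphisms of $[0,1]^2$ is not classifiable by countable structures [Hj, §§4.2–4.3]. He conjectured that *every* continuous action of $\mathrm{Homeo}([0,1])$ on a Polish space is classifiable by countable structures [Hj, Conjecture 10.6].

To my knowledge, the conjecture has been proved only for particular actions. These include the action on closed subsets of the interval ([Hj, Exercise 4.13], [CG]) and the conjugation action on continuous self-maps, treated by Bruin and Vejnar [BV]. They asked whether it holds for closed binary relations on the interval. General classification theorems are known for non-archimedean groups [BK], locally compact groups [K1] and locally compact metric structures [Ma]. They do not apply to arbitrary actions of $\mathrm{Homeo}([0,1])$.

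Throughout, $M$ is $[0,1]$, $\mathbb R$ or $S^1$, and $\mathrm{Homeo}(M)$ has the compact-open topology.

**Theorem A.** *Let $G$ be a closed subgroup of $\mathrm{Homeo}(M)$. The orbit equivalence relation of every Borel action of $G$ on a standard Borel space is classifiable by countable structures.*

This proves Hjorth's conjecture and answers the question of Bruin and Vejnar. It applies, for example, to sequences of closed relations of any arities on $M$, and to conjugacy of the actions of any countable group on $M$. By [Hj, Corollary 3.19], it implies that none of these groups has a turbulent action. Hjorth's results above show that neither the upper bound nor the dimension can be improved. The conclusion also fails for non-closed Polishable subgroups such as the $C^1$ diffeomorphism group [HV].

The same method gives a dichotomy for the groups themselves. A *flow* in $G$ is a continuous homomorphism $\mathbb R\to G$. A group is *non-archimedean* if its open subgroups form a neighbourhood basis at the identity.

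**Theorem B.** *Let $G$ be a closed subgroup of $\mathrm{Homeo}(M)$. Exactly one of the following holds.*

1. *$G$ preserves a countable dense subset of $M$. In this case $G$ is non-archimedean.*
2. *$G$ contains a nontrivial flow.*

Ghys [Gh] asked whether every closed transitive subgroup of $\mathrm{Homeo}_+(S^1)$ is conjugate to one of
$$\mathrm{SO}(2),\qquad \mathrm{PSL}_k(2,\mathbb R),\qquad \mathrm{Homeo}_k(S^1)\qquad(k\ge1).\tag{1}$$
The last two are the $k$-fold covers of $\mathrm{PSL}(2,\mathbb R)$ and $\mathrm{Homeo}_+(S^1)$. Giblin and Markovic [GM, Theorem 1.2] proved this for closed transitive subgroups that contain a nonconstant continuous path. Theorem B removes that hypothesis.

**Corollary C.** *Every closed subgroup of $\mathrm{Homeo}_+(S^1)$ either has a countable (possibly finite) orbit or is conjugate to a group in (1). In particular, every closed transitive subgroup is conjugate to a group in (1).*

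**Method.** As in [Hj] and [BV], we attach to each object $x$ a canonical countable subset of the interval. We then show that the choices made away from its closure do not matter. For an arbitrary action, our canonical set consists of the values that certain equivariant Borel functions take on nonmeager sets.

Away from this set, the relevant functions of one variable are continuous and monotone, and their graphs never meet (§3). Hölder's theorem then describes the effect of naming one more point (§4). A back-and-forth argument produces many automorphisms of $x$ (§5), and both theorems follow (§§6–7). The monotonicity and exchange arguments are inspired by o-minimality [PiS], and the case division in §7 by the trichotomy theorem [PeS]. No results from model theory are used.

## 2. Bases and generic points

Let $I=[0,1]$ and let $H$ be the group of increasing homeomorphisms of $I$. If $g_n\in H$ converge to $h\in H$ pointwise on a dense set, then $g_n\to h$ in $H$. An *interval* is a nonempty open subinterval of $(0,1)$, and a *box* is a finite product of intervals.

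We write $\exists^*$ for "for nonmeager many" and $\forall^*$ for "for comeager many". We freely use the Kuratowski–Ulam theorem and the fact that these quantifiers preserve Borel sets [K2, 8.41, 16.1]. For $S\subseteq I$ put
$$\inf{}^*S=\sup\{r\in I:S\cap[0,r)\text{ is meager}\},\qquad \sup{}^*S=\inf\{r\in I:S\cap(r,1]\text{ is meager}\}.$$

Fix a continuous action of $H$ on a Polish space $X$. Let $H$ act diagonally on each $X\times I^n$.

### Languages

A *predicate* is a Borel set $R\subseteq X\times I^n$, and a *term* is a Borel map $X\times I^n\to I$. Sections of predicates are written $R_{x,a}$. A *language* is a countable set of predicates and terms with the following properties.

* **(L1)** It contains the constants $0,1$, the coordinate maps and the predicate $t_1<t_2$. It is closed under Boolean combinations of predicates, and under substitution of terms for the $I$-variables of predicates and terms.
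* **(L2)** With $R(x,a,t)$, it contains the predicate $\exists^*t\,R(x,a,t)$ and the terms $\inf^*R_{x,a}$ and $\sup^*R_{x,a}$.
* **(L3)** Suppose it contains $R(x,a,p,q)$, where $p,q\in I^m$, and every section $R_{x,a}\subseteq I^m\times I^m$ is open. Then it contains the predicate $R^{\rm tc}$ whose sections are the transitive closures of the relations $R_{x,a}$.

The predicate $R^{\rm tc}$ is Borel because, by openness, the intermediate points of a chain can be taken rational. Thus every countable set of predicates and terms generates a language.

Let $\mathcal L$ be the language generated by the open sets $H\cdot U$, where $U$ runs through a countable basis of $X\times I^n$ and $n\geq0$. The operations above respect the action. So *all predicates of $\mathcal L$ are invariant and all its terms are equivariant.*

**Lemma 2.1.** *Let $(a_i)$ and $(b_i)$ be dense sequences in $I$. Suppose that $(x,a_1,\dots,a_n)$ and $(y,b_1,\dots,b_n)$ satisfy the same predicates of $\mathcal L$ for every $n$. Then some $h\in H$ satisfies $hx=y$ and $h(a_i)=b_i$ for all $i$.*

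*Proof.* The map $a_i\mapsto b_i$ is an order isomorphism of dense sets, so it extends to some $h\in H$. The generating predicates show that $(y,b_1,\dots,b_n)$ lies in the orbit closure of $(x,a_1,\dots,a_n)$. Hence there are $g_n\in H$ with $g_nx\to y$ and $g_n(a_i)\to b_i$ for each $i$. Then $g_n\to h$, so $hx=y$. ∎

### The canonical countable sets

For $a\in I^n$, let $C_x(a)$ be the set of all $b\in I$ such that
$$\{u\in I^m:\varphi(x,a,u)=b\}\ \text{ is nonmeager}$$
for some term $\varphi\in\mathcal L$. A disjoint family of nonmeager Borel sets is countable, so $C_x(a)$ is countable. It contains $0$, $1$ and the entries of $a$, and $C_{gx}(ga)=gC_x(a)$ for $g\in H$.

If all entries of a tuple $b$ lie in $C_x(a)$, then $C_x(b)\subseteq C_x(a)$. To see this, substitute terms, using separate auxiliary variables, and recall that a finite product of nonmeager Borel sets is nonmeager.

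The relation $b\in C_x(a)$ is Borel. By the Lusin–Novikov theorem [K2, 18.10], there are terms $c_{n,j}$, not necessarily equivariant, with $C_x(a)=\{c_{n,j}(x,a):j\in\mathbb N\}$. It follows that the sets
$$Z_n=\{(x,a,t):t\notin\overline{C_x(a)},\text{ and $t$ is neither an isolated nor an interior point of }\overline{C_x(a,t)}\}$$
are Borel. Let $\mathcal L^+$ be the language generated by $\mathcal L$, the rational constants, the $c_{n,j}$ and the $Z_n$. It is used only to define genericity.

**Until the end of §5 we fix $x\in X$ and omit it from the notation.**

A *base* is a set $A=C(a)$ with $a$ a finite tuple. We write $A[b]=C(a,b)$, which does not depend on the choice of $a$. A set is *$A$-definable* if it is a section $R_{a'}$ with $R\in\mathcal L^+$ and $a'$ a tuple from $A$. Using the terms $c_{n,j}$, we can always take $a'=a$.

A point of $I$ is *generic over $A$* if it lies in no meager $A$-definable subset of $I$. Generic points form a comeager set. A point generic over a base is generic over every smaller base. The relation "$t$ is generic over $C_x(a)$" is Borel in $(x,a,t)$.

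**Lemma 2.2.** *If $s$ is generic over $A$ and $t$ is generic over $A[s]$, then $t$ is generic over $A$ and $s$ is generic over $A[t]$.*

*Proof.* We show that the hypothesis is equivalent to the symmetric condition that $(s,t)$ lies in no meager $A$-definable set $S\subseteq I^2$. For such an $S$, the set $\{r:S_r\text{ is nonmeager}\}$ is meager and $A$-definable. This gives one direction.

Conversely, $S\times I$ is meager for meager $S\subseteq I$. Also, for every $A$-definable $S\subseteq I^2$, the set $\{(r,r')\in S:S_r\text{ is meager}\}$ is meager and $A$-definable. ∎

## 3. Curves and links

A *gap* over a base $A$ is a component of $I\setminus\overline A$. In this section fix $A$ and a gap $P$ over it. Terms and predicates may have parameters from $A$, which we suppress.

A Borel function $f:J\to I$ on an interval $J\subseteq P$ is a *local function* if there are a term $\psi\in\mathcal L$ and a box $B$ such that
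$$\psi(s,u)=f(s)\quad\text{for comeager many }(s,u)\in J\times B.$$
We say that $\psi$ *represents* $f$ on $J\times B$. The identity and the constants with values in $A$ are local functions.

**Plateau principle.** *Let $e(v)$ be an expression built by (L1)–(L3) from $\mathcal L$, parameters in $A$, and local functions $f_1,\dots,f_k$ on $J$. Suppose that the $f_i$ are evaluated only at variables that range over subintervals of $J$ and are bound by $\exists^*$, $\forall^*$, $\inf^*$ or $\sup^*$. If $e(v)$ is constant on a nonempty open set of tuples $v$, then its value there lies in $A$, and hence not in $J$.*

Here (L3) is allowed only for relations that are open whatever Borel functions are substituted for the $f_i$.

To prove the principle, replace each $f_i$ by $\psi_i(\cdot,u_i)$, where $\psi_i$ represents $f_i$ on $J\times B_i$. This gives a term of $\mathcal L$ in the variables $(u,v)$. For comeager many $u\in\prod B_i$, the replacement changes the $f_i$ only on a meager set, so it does not change $e(v)$. The term therefore takes the given value on a nonmeager set.

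**Lemma 3.1.** *Consider local functions on an interval $J\subseteq P$.*

(a) *For $R\in\mathcal L$, the set $S=\{s\in J:R(f_1(s),\dots,f_k(s))\}$ is meager or comeager in $J$.*

(b) *Two continuous local functions agree everywhere or nowhere.*

(c) *Every local function agrees on a comeager set with a continuous function. The latter is strictly monotone, or is constant with value in $A$.*

*Proof.* (a) Suppose not. After possibly negating $R$, there are intervals $N_1<N_2$ in $J$ with $S$ meager in $N_1$ and comeager in $N_2$. Then $\inf^*(S\cap(c,d))$ is a point of $J$ independent of $(c,d)\in N_1\times N_2$. This contradicts the plateau principle.

(b) Suppose not. Then a component of $\{f\ne g\}$ has an endpoint $e\in J$. By symmetry, assume that $f<g$ on $(c_0,e)$ and $f(e)=g(e)$. For $c<d$ in $J$, let $R(p,q)$ be the relation
$$p<q\ \wedge\ \exists^*p'\in(c,p)\ \exists^*q'\in(q,d)\ \exists^*w\ \forall^*s\in(p',q')\ \big(f(s)<w<g(s)\big).$$
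It is open in $(p,q)$ for arbitrary Borel $f,g$. For our continuous functions it says that $c<p<q<d$ and $\max_{[p,q]}f<\min_{[p,q]}g$. Consequently
$$\sup{}^*\{q:R^{\rm tc}(p,q)\}=e\qquad\text{whenever }c_0<c<p<e<d.$$
This contradicts the plateau principle.

(c) Choose a comeager $Y\subseteq J$ such that $f|_Y$ is continuous. For $c<d$ in $J$, the supremum of $f$ on $Y\cap(c,d)$ is
$$\mu(c,d)=\sup{}^*\{w:\exists^*s\in(c,d)\ f(s)>w\}.$$
Suppose that $s_1<s_2<s_3$ lie in $Y$ and that $f(s_1),f(s_3)<w<f(s_2)$. Choose intervals $N_1\ni s_1$ and $N_3\ni s_3$ in $J$ such that $f<w$ on $Y\cap(N_1\cup N_3)$. Then
$$\inf{}^*\{r\in(c,d):\mu(c,r)=\mu(c,d)\}$$
is a point of $J$ independent of $(c,d)\in N_1\times N_3$, which is impossible. The same argument applies with infima in place of suprema. So $f(s_2)$ always lies between $f(s_1)$ and $f(s_3)$, and $f|_Y$ is monotone.

After changing $f$ on a meager set, we may assume it is monotone on $J$, say nondecreasing. If it had a jump at $e$, then $\inf^*\{s\in(c,d):f(s)>w\}$ would equal $e$ for all $c<e<d$ in $J$ and all $w$ inside the jump. Hence $f$ is continuous.

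If $f$ has the constant value $w$ on a subinterval, then $\mu(c,d)=w$ for all $c<d$ in that subinterval. So $w\in A$, and $f\equiv w$ by (b). ∎

A *curve* on $P$ over $A$ is a continuous function $P\to I$ that is a local function near every point. A nonconstant curve is a *link*. If $A\subseteq A'$ are bases, a curve over $A$ restricts to a curve over $A'$ on each gap over $A'$ contained in $P$.

**Lemma 3.2.**

(a) *Two curves on $P$ agree everywhere or nowhere. Every continuous local function extends to a curve.*

(b) *Constant curves have values in $A$. Every link is a homeomorphism from a gap onto a gap. Inverses and compositions of links are links.*

*Proof.* (a) The first assertion follows from Lemma 3.1(b) and connectedness. It holds equally for functions defined only on a subinterval of $P$.

Let $f_0$ be continuous and represented by $\psi$ on $J_0\times B_0$. Consider the continuous extensions of $f_0$ to subintervals of $P$ that are represented near each point by this same $\psi$, with the same parameters. The box may vary from point to point. Any two such extensions agree on their common domain, so there is a largest one, $f:J\to I$. Suppose that $e=\sup J$ lies in $P$. The left endpoint is treated symmetrically.

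Let $R((s,u),(s',u'))$ say that $s<s'$ and that there are an interval $N\ni s,s'$ and boxes $B\ni u$, $B'\ni u'$ with
$$\psi(r,v)=\psi(r,v')\quad\text{for comeager many }(r,v,v')\in N\times B\times B'.$$
The displayed condition says that $\psi$ agrees with a single function of $r$ on comeager subsets of $N\times B$ and $N\times B'$. It persists when $N,B,B'$ shrink, so "there are" can be replaced by $\exists^*$ over their endpoints. Thus $R$ is given by a predicate of $\mathcal L$ with open sections.

Say that $(r,v)$ *lies on $f$* if $\psi$ represents $f$ on a box containing $(r,v)$. Suppose that $(r,v)$ lies on $f$ and that $N,B,B'$ witness $R((r,v),(r',v'))$. The continuous function represented on $(N\cap P)\times B$ agrees with $f$ near $r$, hence on $N\cap J$. By maximality, $N\cap P\subseteq J$. So $e\notin N$, $r'\in J$, and $(r',v')$ lies on $f$.

For $(s,u)\in J_0\times B_0$, let $e(s,u)$ be the supremum of the open set
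$$\{r:\exists^*v\ R^{\rm tc}((s,u),(r,v))\}.$$
By openness, $\exists^*$ is the same as $\exists$ here, and the supremum equals $\sup^*$. We have shown that $s<e(s,u)\le e$.

Suppose $e(s,u)<e$. Choose a box $N\times B$ on which $\psi$ represents $f$, with $e(s,u)\in N$. Some $(r,v)$ with $r\in N$ can be reached from $(s,u)$ by $R$-steps. It lies on $f$, so one more step leads to a point $(r',v')\in N\times B$. Another step leads to $(r'',v')$ for any $r''>r'$ in $N$. This contradicts the definition of $e(s,u)$.

Hence $e(s,u)=e$ throughout $J_0\times B_0$. This gives $e\in A$, a contradiction. So $J=P$.

(b) Constant curves have values in $A$ by Lemma 3.1(c). By (a), a link $f$ takes no value in $A$. It is therefore strictly monotone by Lemma 3.1(c), and $f(P)$ lies in a gap $Q$.

Suppose $f$ is increasing and represented by $\psi$ on $J\times B$. Take intervals $N_1<J_1<N_2$ in $J$. Then
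$$f^{-1}(w)=\inf{}^*\{s\in(c,d):\psi(s,u)>w\}$$
for comeager many $u\in B$ and all $w\in f(J_1)$, $c\in N_1$, $d\in N_2$. The decreasing case is similar. So $f^{-1}$ is a local function near each point of $f(P)$, and by (a) it extends to a link $g$ on $Q$. This link is injective and maps $Q$ into a gap, which must be $P$. Since $g(f(P))=P$, we get $f(P)=Q$.

Finally, suppose $\psi$ and $\psi'$ locally represent composable links $f$ and $f'$. Then $\psi'(\psi(s,u),u')$ locally represents $f'\circ f$, because the homeomorphism $f$ preserves category. ∎

Call a point *free over $A$* if it is generic over $A$ and lies in a gap over $A$.

**Lemma 3.3.** *Let $s\in P$ be free over $A$.*

(a) *$A[s]=\{f(s):f\text{ is a curve on }P\}$.*

(b) *For curves $f_1,\dots,f_k$ and $R\in\mathcal L$, the truth of $R(f_1(s),\dots,f_k(s))$ does not depend on the free point $s\in P$.*

(c) *If $f$ is a link on $P$, then $f(s)$ is free over $A$ and $A[f(s)]=A[s]$.*

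*Proof.* Let a curve $f$ be represented by $\psi$ on a rational box $J\times B$ with $s\in J$. For every $r\in J$,
$$f(r)=\sup{}^*\{w:\exists^*d\in J\ (d>r\ \wedge\ \forall^*r'\in(r,d)\ \forall^*u\in B\ \ \psi(r',u)>w)\}.$$
So $f|_J$ is given by a term of $\mathcal L^+$ with parameters in $A$.

(a) The set $\{r\in J:\exists^*u\in B\ \psi(r,u)\ne f(r)\}$ is meager and $A$-definable, so it omits $s$. Thus $\psi(s,u)=f(s)$ for comeager many $u\in B$, and $f(s)\in A[s]$.

Conversely, let $b\in A[s]$. Choose $\psi\in\mathcal L$ and a rational box $B$ with $\psi(s,u)=b$ for comeager many $u\in B$. The $A$-definable set
$$S=\{r:\forall^*u,v\in B\ \ \psi(r,u)=\psi(r,v)\}$$
contains $s$. The points of $S$ having no neighbourhood in which $S$ is comeager form a meager $A$-definable set. So $S$ is comeager in a rational interval $J$ with $s\in J\subseteq P$. Then $\psi$ represents a local function on $J\times B$. Its continuous version extends to a curve $f$, and the preceding paragraph gives $b=f(s)$.

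(b) By Lemma 3.1(a) and connectedness, the set where the predicate holds is meager or comeager in $P$. Its intersection with a small rational interval around $s$ is $A$-definable. So it contains $s$ exactly when it is comeager.

(c) If $S$ is meager and $A$-definable, so is $J\cap f^{-1}(S)$ for a small rational interval $J\ni s$. Hence $f(s)$ is free. Now apply (a) to $f$ and $f^{-1}$. ∎

## 4. Adding a free point

Two gaps over $A$ are *linked* if a link maps one onto the other. The links from $P$ to itself form a group $\Gamma_P=\Gamma_P(A)$. It acts freely on $P$ by Lemma 3.2(a).

Hölder's theorem (see [Gh] or [Na]) gives an injective homomorphism $\tau:\Gamma_P\to\mathbb R$ and a continuous nondecreasing surjection $\pi:P\to\mathbb R$ with
$$\pi(\gamma t)=\pi(t)+\tau(\gamma).$$
All orbits have the same set $\Lambda_P$ of accumulation points in $P$. If $\Gamma_P$ is not cyclic, then $\tau(\Gamma_P)$ is dense, and $\Lambda_P$ is the set of points at which $\pi$ is not locally constant. There are thus three types of gap.

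* *Cyclic:* $\Gamma_P$ is trivial or infinite cyclic, it acts properly, and $\Lambda_P=\emptyset$.
* *Minimal:* $\Lambda_P=P$, and $\pi$ is a homeomorphism.
* *Exceptional:* $\Lambda_P$ is nonempty, perfect and nowhere dense in $P$. Each orbit meets each component of $P\setminus\Lambda_P$ at most once.

If $\Gamma_P$ is nontrivial, every orbit accumulates at both endpoints of $P$.

If $P$ is also a gap over a base $A'\supseteq A$, then $\Gamma_P(A)\subseteq\Gamma_P(A')$. If moreover $\Gamma_P(A)$ is not cyclic, the two groups have the same $\Lambda_P$, because a map $\pi$ for the larger group serves for both.

Let $\Omega(A)$ be obtained from $I\setminus\overline A$ by removing $\Lambda_P$ for every exceptional gap $P$. Its components are the *chambers* over $A$. Links conjugate the groups $\Gamma_P$. So linked gaps have the same type, and links map chambers onto chambers.

**Lemma 4.1.** *Let $s$ be free over $A$, and let $P$ be its gap.*

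(a) *$s\in\Omega(A)$.*

(b) *A gap $Q$ not linked to $P$ remains a gap over $A[s]$. If $Q$ is linked to $P$, then $A[s]\cap Q$ is one $\Gamma_Q$-orbit. Its closure in $Q$ is that orbit together with $\Lambda_Q$.*

(c) *If $P$ is minimal, then $s$ is an interior point of $\overline{A[s]}$. Otherwise $A[s]$ meets the chamber $D\ni s$ in a set that is closed and discrete in $D$, so $s$ is isolated in $\overline{A[s]}$. In the latter case the components of $D\setminus A[s]$ are gaps over $A[s]$, each with an endpoint in $A[s]\setminus A$.*

(d) *If $t$ is free over $A[s]$, then $t$ is free over $A$ and $s$ is free over $A[t]$.*

*Proof.* Part (b) follows from Lemmas 3.2 and 3.3(a).

Write $A=C(a)$ with $a\in I^n$. By (b), a generic point belongs to the section $(Z_n)_a$ exactly when it lies in $\Lambda_Q$ for an exceptional gap $Q$. So this section is meager. It is $A$-definable, and therefore contains no generic point. This proves (a). Part (c) follows from (a) and (b).

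For (d), Lemma 2.2 leaves only $s\notin\overline{A[t]}$ to be checked. This follows from (b) if the gap of $t$ over $A$ is not linked to $P$. If it is linked, then $P$ is not minimal, since $t\notin\overline{A[s]}$. So $s\notin\Lambda_P$ by (a). Also $s\ne f(t)$ for every link $f$, since otherwise $t=f^{-1}(s)\in A[s]$. Apply (b) again. ∎

The sets $\Lambda_P$ depend on infinitely many terms at once, so the plateau principle does not apply to them. The next lemma provides the control we need.

**Lemma 4.2.** *Let $s$ be free over $A$, with gap $P$. The exceptional gaps over $A[s]$ are exactly the exceptional gaps over $A$ that are not linked to $P$, and their sets $\Lambda$ are unchanged. Consequently*
$$\Omega(A[s])=\Omega(A)\setminus\overline{A[s]}.\tag{2}$$

*Proof.* We have already seen that unlinked exceptional gaps persist with the same $\Lambda$. Let $J$ be an exceptional gap over $A[s]$, and choose $t\in J$ free over $A[s]$. By Lemma 4.1(b), the set
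$$K=\overline{A[s,t]}\cap J$$
is uncountable and nowhere dense, and it accumulates at both endpoints of $J$.

*Step 1: $J$ has no endpoint in $A[s]\setminus A$.* Suppose $e$ is such an endpoint. By Lemma 3.3, $e$ is free over $A$ and $A[e]=A[s]$. By Lemma 4.1(d), $e$ is free over $A[t]$. So it is an isolated or an interior point of $\overline{A[t][e]}=\overline{A[s,t]}$. Both possibilities contradict the description of $K$.

*Step 2.* Let $Q\supseteq J$ be the gap over $A$. By Step 1 and Lemma 4.1(b), either $J=Q$, or $Q$ is exceptional and $J$ is one of its chambers. In the first case $Q$ is not linked to $P$, and it is not minimal over $A$, since minimality would persist. So if the lemma fails, $J$ is a chamber over $A$ in a non-minimal gap.

In that case Lemma 4.1(c), applied to $t$, shows that $J\setminus A[t]$ is a union of gaps over $A[t]$, each with an endpoint in $A[t]\setminus A$. None of them is exceptional, by Step 1 applied to $t$. Since $s$ is free over $A[t]$, the set $\overline{A[t][s]}$ either meets such a gap in a countable set or contains it. Hence $K$ is countable or has interior, a contradiction.

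Formula (2) follows, because $\Lambda_Q\subseteq\overline{A[s]}$ when $Q$ is linked to $P$. ∎

## 5. The homogeneity theorem

Let $s,s'$ be free over $A$ and in the same chamber. By Lemmas 3.2(a) and 3.3, the rule
$$\theta(f(s))=f(s')\qquad(f\text{ a curve on the gap of }s)$$
defines a bijection $\theta:A[s]\to A[s']$. It fixes $A$ pointwise, sends $s$ to $s'$, and preserves all predicates of $\mathcal L$. We call it a *move over $A$*.

A *transport* is a finite composition of moves, possibly over different bases. The inverse of a transport is a transport.

**Lemma 5.1.** *Let $\theta:A_1\to A_2$ be a transport, and let $t$ be free over $A_1$. Then $\theta$ extends to a transport $A_1[t]\to A_2[t']$ for some $t'$ free over $A_2$.*

*Proof.* By induction it suffices to treat one move $\theta:A[s]\to A[s']$. Let $D$ be the chamber containing $s$ and $s'$. For $r\in\Omega(A)$, let $O(r)$ be the set of values at $r$ of links over $A$. Put
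$$W=\{(r,r')\in\Omega(A)^2:r'\notin\overline{O(r)}\}.$$
By (2), $W_r=\Omega(A[r])$ whenever $r$ is free over $A$.

On a product $D_1\times D_2$ of chambers, $W$ has one of three forms.

* If no link maps $D_1$ onto $D_2$, it is the whole product.
* If $D_1$ and $D_2$ are linked minimal gaps, it is empty.
* Otherwise it is the complement of the graphs of the links that map $D_1$ onto $D_2$. These links are a single map, or a family $f\gamma^n$ ($n\in\mathbb Z$) with $\gamma$ fixed-point free. Their graphs are disjoint and form a locally finite family.

Thus $W$ is open and symmetric. Its component containing $(s,t)$ is a band
$$\{(r,r'):r\in D,\ \alpha(r)<r'<\beta(r)\},$$
where $\alpha<\beta$ are continuous on $D$.

The band contains a continuous graph over $D$ through $(s,t)$. Approximating that graph by a staircase, we find $s=s_0,s_1,\dots,s_k=s'$ and $t=t_0,t_1,\dots,t_k$ such that all the segments
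$$(s_i,t_i)\longrightarrow(s_i,t_{i+1})\longrightarrow(s_{i+1},t_{i+1})$$
lie in $W$. Perturb $s_1,\dots,s_{k-1}$ to make them generic over $A$. Then perturb each $t_{i+1}$ to make it generic over both $A[s_i]$ and $A[s_{i+1}]$.

The vertical segment shows that $t_i$ and $t_{i+1}$ are free and in one chamber over $A[s_i]$. It gives a move $A[s_i,t_i]\to A[s_i,t_{i+1}]$ that fixes $A[s_i]$ pointwise.

By Lemma 4.1(d), $s_i$ and $s_{i+1}$ are free over $A[t_{i+1}]$. Since $W$ is symmetric, the horizontal segment shows that they lie in one chamber over that base. This gives a move $A[s_i,t_{i+1}]\to A[s_{i+1},t_{i+1}]$. Every curve $f$ over $A$ restricts to a curve over $A[t_{i+1}]$, so this move sends $f(s_i)$ to $f(s_{i+1})$.

The composition of all these moves extends $\theta$, and $t'=t_k$ is free over $A[s']$. ∎

**Theorem 5.2.** *Every move extends to a homeomorphism $g\in H$ with $gx=x$.*

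*Proof.* Every interval either meets a given base or contains a point free over it. Apply Lemma 5.1 alternately to the current transport and to its inverse. We obtain an increasing sequence of transports, starting with the given move, whose domains and ranges eventually meet every rational interval. Their union is a bijection between countable dense sets that preserves all predicates of $\mathcal L$. Apply Lemma 2.1 with $y=x$. ∎

In particular, *all generic points of a chamber over $C_x(a)$ lie in a single orbit of the stabilizer of $(x,a)$.*

## 6. Proof of Theorem A

We first treat a continuous action of $H$ on a Polish space $X$, and now let $x$ vary. Write $\sim$ for orbit equivalence on each $X\times I^n$.

For each rational interval $N$, the set of $(x,a,t)$ with $t\in N$ generic over $C_x(a)$ is Borel and has nonmeager sections. By large-section uniformization [K2, 18.6], we can select such a $t$ as a Borel function of $(x,a)$. Redefine this function to be $0$ whenever $N\cap C_x(a)\ne\emptyset$.

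For each $n$, list these functions together with the $c_{n,j}$ as $d_{n,0},d_{n,1},\dots$, repeating each infinitely often. The set
$$\Delta_x(a)=\{d_{n,j}(x,a):j\in\mathbb N\}$$
is dense in $I$. It contains $C_x(a)$, and its other points are free over $C_x(a)$.

**Claim.** *If $(x,a)\sim(y,b)$ and $t\in\Delta_x(a)$, then $(x,a,t)\sim(y,b,t')$ for some $t'\in\Delta_y(b)$.*

Let $g(x,a)=(y,b)$. If $t\in C_x(a)$, take $t'=g(t)$. Otherwise let $D$ be the chamber of $t$. By Theorem 5.2, the set $\{r:(y,b,r)\sim(x,a,t)\}$ is comeager in $g(D)$. Choose $t'\in\Delta_y(b)\cap g(D)$. This point is free over $C_y(b)$, because $g(D)$ misses $C_y(b)$. By Theorem 5.2 for $y$, the set $\{r:(y,b,r)\sim(y,b,t')\}$ is comeager near $t'$. The two sets meet, which proves the claim.

For $\sigma\in\mathbb N^{<\mathbb N}$, define a tuple $a_\sigma(x)\in I^{|\sigma|}$ recursively. Start with the empty tuple and put
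$$a_{\sigma^\frown j}(x)=\big(a_\sigma(x),\ d_{|\sigma|,j}(x,a_\sigma(x))\big).$$
Let $T(x)$ be the tree $\mathbb N^{<\mathbb N}$, ordered by extension, with one unary relation for each predicate $R\subseteq X\times I^n$ of $\mathcal L$. That relation holds at $\sigma$ if $|\sigma|=n$ and $(x,a_\sigma(x))\in R$. The map $T$ is Borel. We show that $x\sim y\iff T(x)\cong T(y)$.

Suppose $x\sim y$. We build a tree isomorphism $\sigma\mapsto\sigma'$ level by level, keeping $(x,a_\sigma(x))\sim(y,a_{\sigma'}(y))$. By the claim, the same orbits occur among the children of $\sigma$ and among those of $\sigma'$. Each occurs infinitely often, so the children can be matched bijectively. The resulting isomorphism preserves the unary relations, because the predicates of $\mathcal L$ are invariant.

Conversely, suppose $T(x)\cong T(y)$. The new points attached to the children of any node are dense in $I$. Choosing children alternately in the two trees, we find corresponding branches whose sequences of points are both dense. These sequences satisfy the hypothesis of Lemma 2.1, so $x\sim y$.

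Every Borel action of a Polish group is Borel isomorphic to a continuous action on a Polish space [BK, Theorem 5.2.1]. So all Borel actions of $H$ are classifiable by countable structures. This property of a Polish group passes to the following groups.

* **Quotients.** An action of a quotient is an action of the group with the same orbits.
* **Closed subgroups.** By the Mackey–Hjorth theorem [Ga, Theorem 3.5.2], each orbit equivalence relation of a closed subgroup Borel reduces to one of the whole group.
* **Extensions of index two.** Let $G_0$ be open of index two in $G$, and let $\rho\in G\setminus G_0$. If $T$ classifies the $G_0$-orbits, then the unordered pair of $T(x)$ and $T(\rho x)$ classifies the $G$-orbits. It is coded by their disjoint union, with an equivalence relation marking the two parts.

Now $\mathrm{Homeo}_+(\mathbb R)\cong H$. The group $\mathrm{Homeo}_+(S^1)$ is a quotient of the closed subgroup of $\mathrm{Homeo}_+(\mathbb R)$ commuting with $t\mapsto t+1$. In each case $\mathrm{Homeo}_+(M)$ is open of index two in $\mathrm{Homeo}(M)$. Theorem A follows. ∎

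## 7. Proofs of Theorem B and Corollary C

First let $G$ be a closed subgroup of $H$. Apply §§2–5 to the Polish $H$-space $X=H/G$ and the identity coset $x$, whose stabilizer is $G$. The countable set $A_*=C(\emptyset)$ is $G$-invariant. If it is dense, the first alternative holds. **Assume it is not dense.** We construct a nontrivial flow in $G$.

### Extending a flow from one gap

Let $P$ be a gap over a base $A$. Enumerate the rational intervals as $N_0,N_1,\dots$ and put $A_0=A$. If $N_n$ lies in a gap over $A_n$ that is not linked to $P$, let $A_{n+1}=A_n[u_n]$ with $u_n\in N_n$ free over $A_n$. Otherwise let $A_{n+1}=A_n$.

By Lemma 4.1(b), $P$ is a gap over every $A_n$. Let $F_n$ be the set of links over $A_n$ with domain $P$. These sets increase with $n$, and we let $F$ be their union. The intervals $f(P)$, for $f\in F$, are pairwise equal or disjoint, and they miss $\bigcup A_n$. Together with $\bigcup A_n$ they form a dense set.

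Let $G_n$ consist of the $g\in G$ that fix $A_n$ pointwise and satisfy $g\circ f=f\circ g$ on $P$ for all $f\in F_n$. Call $h\in\mathrm{Homeo}_+(P)$ *attainable* if $g_n|_P\to h$ pointwise for some sequence $g_n\in G_n$.

In that case $g_n\to fhf^{-1}$ on each $f(P)$, and $g_n\to\mathrm{id}$ on $\bigcup A_n$. So there is a well-defined $\tilde h\in H$ equal to $fhf^{-1}$ on each $f(P)$ and to the identity elsewhere. We have $g_n\to\tilde h$, and hence $\tilde h\in G$.

If $(h_r)_{r\in\mathbb R}$ is a nontrivial flow on $P$ consisting of attainable maps, then $(\tilde h_r)$ is a nontrivial flow in $G$. It remains to find $A$ and $P$ for which such a flow exists.

### Case 1: some base $A$ has a minimal gap $P$

Put $h_r(t)=\pi^{-1}(\pi(t)+r)$, with $\pi$ as in §4. This flow commutes with $\Gamma_P(A)$. The gap $P$ is minimal, hence a chamber, over every $A_n$.

Fix $r$ and $n$. Choose $s\in P$ such that $s$ and $h_r(s)$ are both generic over $A_n$. By Theorem 5.2, the move from $s$ to $h_r(s)$ over $A_n$ extends to some $g\in G$. For $f\in F_n$ and $\gamma\in\Gamma_P(A)$,
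$$g(f\gamma s)=f\gamma h_r(s)=fh_r(\gamma s).$$
The points $\gamma s$ are dense in $P$, so $g\circ f=f\circ h_r$. Taking $f=\mathrm{id}$ gives $g|_P=h_r$. Thus $g\in G_n$, and $h_r$ is attainable.

### Case 2: no base has a minimal gap

Call a tuple $a=(a_1,\dots,a_k)$ *free over $A$* if each $a_i$ is free over $A[a_1,\dots,a_{i-1}]$. By Lemma 4.1(d), permutations of free tuples are free, and hence so are subtuples.

**Lemma 7.1.** *In Case 2, let $a$ be a nonempty free tuple over a base $A$.*

(a) *Every point of $A[a]\setminus A$ is isolated in $A[a]$.*

(b) *If a gap $J$ over $A[a]$ has an endpoint in $A[a]\setminus A$, then $\Gamma_J(A[a])$ is trivial.*

(c) *$A[a]=\bigcup_iA[a_i]$.*

*Proof.* (a) Suppose the point $e$ first appears in $A[a_1,\dots,a_i]$. By Lemma 3.3, replacing $a_i$ by $e$ gives a free tuple that generates the same base. Permute the tuple so that $e$ comes last, and apply Lemma 4.1(c).

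(b) Take $t\in J$ free over $A[a]$. If the group were nontrivial, $A[a,t]$ would accumulate at both endpoints of $J$. This contradicts (a) for the tuple $(a,t)$.

(c) It suffices to treat pairs over arbitrary bases. The general case then follows by induction, on applying the result to the last two entries.

Call $(s,u,t)$ a *triangle over $A$* if $(s,u)$ is free over $A$ and
$$t\in A[s,u]\setminus(A[s]\cup A[u]).$$
We must show that triangles do not exist. Suppose $(s,u,t)$ is one. By Lemma 3.3, $t$ is free over $A[s]$ and $A[s,t]=A[s,u]$. Likewise $t=f(s)$ for a link $f$ over $A[u]$.

Let $J$ be the gap of $t$ over $A[s]$. By (a), there is a gap $L$ over $A[s]$ with left endpoint $s$. By (b), there is at most one link $\ell:L\to J$ over $A[s]$. If it exists, then $\ell(s')$ tends to an endpoint of $J$ as $s'\downarrow s$, while $f(s')\to t$.

Choose $s'\in L$ close to $s$ and generic over $A[s,u]$, with $t'=f(s')$ outside the countable set $A[s,u]$. If $s'$ is close enough to $s$, then $t$ and $t'$ lie in the same chamber over $A[s]$. They also lie in the same gap $J'$ over $A[s,s']$, which is either $J$ or a component of $J\setminus\{\ell(s')\}$. By Lemma 2.2, $t$ is free over $A[s,s']$. Moreover
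$$t'\in A[u,s']\subseteq A[s,s',t],\qquad t'\ne t.$$
So $\Gamma_{J'}(A[s,s'])$ is nontrivial. By (b), $J'$ has no endpoint in $A[s,s']\setminus A$. Hence $J'=J$, and $J$ has no endpoint in $A[s]\setminus A$. By Lemma 4.1(c), $s$ and $t$ lie in different chambers over $A$.

We have shown that the first and last entries of any triangle, over any base, lie in different chambers. But $(t,s',t')$ is a triangle over $A[s]$. Indeed, $(t,s')$ is free over $A[s]$, and $t'$ belongs to $A[s,t,s']$ but to neither $A[s,t]$ nor $A[s,s']$. Its first and last entries lie in the same chamber over $A[s]$, a contradiction. ∎

Choose $s$ free over $A_*$. Let $A=A_*[s]$, and let $P$ be the gap over $A$ with left endpoint $s$. We show that *every* $h\in\mathrm{Homeo}_+(P)$ is attainable.

Each $A_n$ is generated over $A_*$ by a free tuple, so $\Gamma_P(A_n)$ is trivial by Lemma 7.1(b). Suppose $g\in G$ fixes $A_n$ pointwise, and let $f\in F_n$. By equivariance of the terms of $\mathcal L$, the map $gfg^{-1}$ is a link over $A_n$ with the same domain and range as $f$. So it equals $f$. Thus $G_n$ is the whole pointwise stabilizer of $A_n$ in $G$.

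Let $b=(b_1,\dots,b_i)$ be a tuple in $P$ that is free over $A_n$. Lemma 7.1(c) gives
$$A_n[b]\cap P=\{b_1,\dots,b_i\}.$$
By Lemma 7.1(b), applied over $A_*$, the components of $P\setminus\{b_1,\dots,b_i\}$ are chambers over $A_n[b]$.

Fix $h$, $n$, and disjoint intervals $U_1,\dots,U_k\subseteq P$. We find $a_j\in U_j$ and $g\in G_n$ with $g(a_j)=h(a_j)$ for all $j$. Suppose this has been done for $j\le i$, and that $b=(h(a_1),\dots,h(a_i))$ is free over $A_n$.

Choose $a_{i+1}\in U_{i+1}$ such that $g(a_{i+1})$ and $h(a_{i+1})$ are both generic over $A_n[b]$. Since $g$ and $h$ are increasing and agree at $a_1,\dots,a_i$, these two points lie in the same chamber over $A_n[b]$. By Theorem 5.2, some element of $G$ fixes $A_n[b]$ pointwise and sends the first point to the second. Composing it with $g$ completes the induction.

For each $n$, the intervals $U_j$ can be chosen so that the points $h(a_j)$ are $1/n$-dense in $P$. By monotonicity, the resulting elements $g_n\in G_n$ converge to $h$ on $P$. So $h$ is attainable, and Case 2 is complete.

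### Conclusion of the proof of Theorem B

We have shown that a closed subgroup of $H\cong\mathrm{Homeo}_+(\mathbb R)$ preserves a countable dense set or contains a nontrivial flow. For a closed subgroup of $\mathrm{Homeo}_+(S^1)$, apply this to the closed group of all its lifts to $\mathbb R$. A countable dense invariant set projects to such a set, and a nontrivial flow projects to a nontrivial flow.

If $G$ contains an orientation-reversing element $\rho$, apply the result to $G\cap\mathrm{Homeo}_+(M)$. In the first alternative, replace the invariant set $S$ by $S\cup\rho S$.

The alternatives exclude each other, because a nontrivial flow has an orbit with interior. In the first alternative, the pointwise stabilizers of finite subsets of the invariant set are closed and of countable index. They are therefore open, by the Baire category theorem. By density and monotonicity they form a neighbourhood basis at the identity. ∎

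### Proof of Corollary C

Suppose that the closed group $G\le\mathrm{Homeo}_+(S^1)$ has no countable orbit. By Theorem B, the path component $G^0$ of the identity is a nontrivial normal subgroup. Its set of common fixed points is closed, proper and $G$-invariant. This set is empty, since otherwise the endpoints of its complementary arcs would form a nonempty countable $G$-invariant set.

Every $G^0$-orbit therefore contains an arc, and so is open. By connectedness, $G^0$ is transitive. Thus $G$ is closed, transitive and contains a nonconstant path. By [GM, Theorem 1.2], it is conjugate to a group in (1). ∎
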